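# Quadratic lifespan for periodic gravity water waves over an arbitrary bottom

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study small, space periodic gravity water waves, in any dimension, above a fixed bottom which is only assumed to be continuous and may have large variations. For every shape of the bottom, and every depth outside a set of Hausdorff dimension zero, we prove that Sobolev data of size $\varepsilon$ give solutions which stay of size $\varepsilon$ for times of order $\varepsilon^{-2}$. For every bottom and every depth, with no non-resonance assumption, the lifespan is at least of order $\varepsilon^{-2}|\log\varepsilon|^{-\kappa}$. The proof combines a paradifferential normal form with exponential bounds on the three wave interactions created by the bottom.

**Contents.** 1. Presentation of the problem. 2. Background on water waves over a periodic bottom. 3. Functional setting. 4. Para-differential reduction. 5. The normal form reduction for the Sobolev energy. A. The Dirichlet–Neumann operator for complex surfaces.

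## 1 Presentation of the problem

Let $d\ge1$ and $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. An incompressible, irrotational perfect fluid moves under unit gravity, without surface tension, in
$$\mathcal D_\eta=\{(x,y)\in\mathbb T^d\times\mathbb R:\ -h+b(x)<y<\eta(t,x)\},\qquad h>0,\quad b\in C(\mathbb T^d),\quad b\le0 .$$
The physical cases are $d=1,2$. The velocity is the gradient of a periodic harmonic function $\Phi$, which satisfies the Neumann condition on the bottom in the variational sense. Let $\psi$ be the trace of $\Phi$ on the free surface, and let $G(\eta)\psi=(\partial_y\Phi-\nabla\eta\cdot\nabla\Phi)|_{y=\eta}$. The Zakharov–Craig–Sulem equations [26, 11] are
$$\partial_t\eta=G(\eta)\psi,\qquad \partial_t\psi=-\eta-\frac12|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)} .\tag{1.1}$$
We take $\eta,\psi$ with zero average and read the second equation modulo constants. The components of the velocity at the surface are
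$$B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta .$$
Solutions are measured by the quantity used in the local theory [1, 2],
$$\mathcal N_s(\eta,\psi)=\|\eta\|_{H^s}+\|\psi\|_{H^s}+\|V\|_{H^{s-1/2}}+\|B\|_{H^{s-1/2}} .$$

### 1.1 Results of the paper

For data of size $\varepsilon$, the usual energy estimates give a lifespan of order $\varepsilon^{-1}$. If the bottom is flat or absent there are no resonant three wave interactions, and normal forms extend the lifespan to $\varepsilon^{-2}$. This argument depends on translation invariance and fails over an uneven bottom. To our knowledge, it has remained open whether periodic waves live for the longer time in that case. We prove the following results.

**Theorem 1.1 (Quadratic life-span).** *There is $s_1=s_1(d)$ with the following property. For every $b\in C(\mathbb T^d)$ with $\max b=0$ there is a set $\mathcal Z_b\subset(0,\infty)$ of Hausdorff dimension zero such that, for $h\notin\mathcal Z_b$ and $s\ge s_1$, there are $\varepsilon_0,c,C>0$ for which the following holds. If $\mathcal N_s(\eta_0,\psi_0)\le\varepsilon<\varepsilon_0$, then (1.1) has a unique classical solution with datum $(\eta_0,\psi_0)$ for $|t|\le c\,\varepsilon^{-2}$, and on this interval*
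$$\mathcal N_s(\eta(t),\psi(t))\le C\varepsilon .$$

**Theorem 1.2 (Every bottom and every depth).** *There is $\kappa=\kappa(d)$ such that for every $h>0$ and $s\ge s_1$ there are $\varepsilon_0,c,C>0$, depending only on $d,s,h$, for which the following holds. For every continuous $b\le0$, if $\mathcal N_s(\eta_0,\psi_0)\le\varepsilon<\varepsilon_0$, then (1.1) has a unique classical solution for $|t|\le c\,\varepsilon^{-2}|\log\varepsilon|^{-\kappa}$, and on this interval*
$$\mathcal N_s(\eta(t),\psi(t))\le C\varepsilon\,\big(\log(e+\varepsilon|t|)\big)^{2s}.$$

No smallness or smoothness of $b$ is required. For $d=2$, the time in Theorem 1.1 is the one known in infinite depth [27]. We do not know whether the logarithms in Theorem 1.2 are needed when $h\in\mathcal Z_b$, and we claim no uniformity as $h\to0$.

#### Ideas of the proof

**Energy estimate.** We replace $(\eta,\psi)$ by a complex unknown $w$. We then look for a cubic correction of the Sobolev energy of the frequencies larger than $N$, so that its time derivative is $O(\|w\|_{H^{s_0}}^2\|w\|_{H^s}^2)$. The frequencies smaller than $N$ are controlled by the conserved Hamiltonian.

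**The linearized equation.** The operator $G(0)$ differs from $|D|$ by a matrix with exponentially decaying entries, however rough the bottom is. The linear frequencies $\nu_n$ are therefore exponentially close to the numbers $\sqrt{|k|}$, $k\in\mathbb Z^d$.

**Three wave interactions.** Since momentum is not conserved, any three modes may interact. The divisors $\nu_{n_3}-\nu_{n_2}-\nu_{n_1}$ accumulate at zero for every bottom, and some of them vanish for a dense set of depths. However, the dispersion is sublinear, so a small divisor forces a gap $\Gamma\gtrsim\nu_{n_3}$ between the two largest wave numbers. This gap is too wide to be filled by the third wave. It must be supplied by the bottom, and this costs a factor close to $e^{-h\Gamma}$.

**Para-differential normal form.** There are three steps.

1. **Paralinearization** (Proposition 4.1). We carry it out for complex $\eta,\psi$, so that tame bounds for the Taylor remainders follow from Cauchy's inequalities.
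2. **Removal of the non-resonant cubic terms** (Proposition 5.2). We expand the low frequency factor in eigenfunctions of $G(0)$ and the other two factors in Fourier series. This keeps the commutator structure which prevents a loss of derivatives.
3. **The quasi-resonant terms.** They have size $e^{-c\sqrt N}$, and $N\sim|\log\varepsilon|^2$ gives Theorem 1.2. For Theorem 1.1 we use a Riccati equation for the dependence of $G(0)$ on $h$. Together with the observability of toral eigenfunctions, it shows that for most depths the divisors are much larger than the coefficients.

#### Overview of the literature

**Local theory.** Uneven bottoms were treated by Lannes [20], and bottoms without regularity by Alazard, Burq and Zuily [1, 2]. Our paralinearization follows Alazard and Métivier [3].

**Large topography.** Existence for times of order $\varepsilon^{-1}$, uniformly in the shallowness parameter, is proved by Mésognon-Gireau [22] with surface tension and by Fradin and Melinand [13] without it. The linear problem over a periodic bottom is studied in [10, 19]. Resonances of three surface waves with the bottom are known in physics as class III Bragg resonances [21].

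**Normal forms with flat or no bottom.** Lifespans of order $\varepsilon^{-2}$ for gravity waves follow from [25, 15, 14] when $d=1$ and from [27] when $d=2$. The time $\varepsilon^{-3}$ in deep water, for $d=1$, is due to Berti, Feola and Pusateri [9]. For waves with surface tension see [7, 8, 16, 12], and see [6] for a survey.

**Techniques taken from earlier work.** Cubic corrections of quasi-linear energies are used in [15, 16, 27]. For a sublinear dispersion law, the divisor of a low–high interaction is essentially the frequency of the low mode; this is exploited in [9] and by Montalto, Murgante and Scrobogna [24]. Separating quasi-resonant from non-resonant terms is a feature of [16, 12]. Berti, Feola and Franzoi [8] use energy conservation to control finitely many three wave resonances, whereas here there are infinitely many quasi-resonances. The depth serves as a parameter for small divisors in [5].

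## 2 Background on water waves over a periodic bottom

**Notation.** We normalize the measure of $\mathbb T^d$ and write $e_k=e^{ik\cdot x}$, $\langle k\rangle=\max(1,|k|)$ and $\|\cdot\|_s=\|\cdot\|_{H^s}$. The $L^2$ product is $\langle\cdot,\cdot\rangle$, and $H^s_0$ is the space of functions with zero average. Unless otherwise stated, constants depend only on $d,s,h$.

An estimate containing $h'$ is meant to hold *for every* $h'\in(0,h)$, with a constant depending also on $h'$. Polynomial factors can thus be absorbed in the corresponding exponentials. The letter $m$ denotes an exponent independent of $s$, which is increased finitely many times. The index $s_0=s_0(d)$ is chosen large afterwards.

### 2.1 The Hamiltonian formalism

System (1.1) is Hamiltonian, and it conserves
$$H(\eta,\psi)=\frac12\int_{\mathbb T^d}\big(\psi\,G(\eta)\psi+\eta^2\big)\,dx .$$
This follows from the symmetry of $G(\eta)$ and from the shape derivative formula [20]
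$$dG(\eta)[\eta']\psi=-G(\eta)(B\eta')-\operatorname{div}(V\eta'),\tag{2.1}$$
which needs no regularity of $b$ (see Lemma A.1). We use the following case of the main theorem of [2].

**Proposition 2.1 (Local existence).** *Let $s>(d+3)/2$. Assume that initially $\mathcal N_s<\infty$, $\eta\ge-h/2$, and the Taylor coefficient $a=1+\partial_tB+V\cdot\nabla B$ is at least $1/2$. Then (1.1) has a unique solution on an interval $[0,T]$. On it, $\mathcal N_s$ is bounded and $(\eta,\psi,V,B)$ is continuous in all lower Sobolev norms.*

The theorem in [2] is stated in uniformly local spaces, and periodicity is preserved by uniqueness. The a priori estimates of that paper bound $T$ from below in terms of the initial value of $\mathcal N_s$. Since (1.1) is reversible, we only consider $t\ge0$.

### 2.2 The linear problem

On functions with zero average, set
$$G=G(0),\qquad \Lambda=G^{1/2},\qquad K=|D|-G .$$
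Let $\mu_1\le\mu_2\le\dots$ be the eigenvalues of $G$, let $(\phi_n)$ be a real orthonormal eigenbasis, and put $\nu_n=\sqrt{\mu_n}$. Let $1=r_1\le r_2\le\dots$ list the numbers $|k|$, $k\in\mathbb Z^d\setminus\{0\}$, with multiplicity. Thus $r_n\simeq n^{1/d}$. We define
$$\rho_n(k)=\mathbf 1_{\{||k|-r_n|\le1\}}+e^{-h'(|k|+r_n)} .$$

**Definition 2.2.** An operator $S$ on $L^2_0$ belongs to $\mathcal K$ if $|\langle Se_l,e_k\rangle|\lesssim e^{-h'(|k|+|l|)}$.

**Lemma 2.3 (Spectrum of $G$).**

*(i) We have $K\in\mathcal K$, $\ r_n\tanh(hr_n)\le\mu_n\le r_n$, and*
$$\langle K\psi,\psi\rangle\ge\iint_{y<-h+b(x)}|\nabla_{x,y}e^{y|D|}\psi|^2 .\tag{2.2}$$

*(ii) Every normalized eigenfunction $\phi$ with eigenvalue $\mu_n$ satisfies*
$$|\hat\phi(k)|\lesssim\rho_n(k),\qquad |\widehat{S\phi}(k)|\lesssim e^{-h'(|k|+r_n)}\quad\text{for }S\in\mathcal K .$$

*(iii) If $|f(x)-f(y)|\le C(x+y)^{M}|x-y|$ for $x,y\ge\tanh h$, then $f(G)-f(|D|)\in\mathcal K$, with bounds depending only on $C,M,d,h$.*

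*Proof.* (i) The quantity $\langle G\psi,\psi\rangle$ is the minimum of the Dirichlet integral over $\mathcal D_0$ among functions with trace $\psi$. Testing with $e^{y|D|}\psi$ gives (2.2). Restricting the minimizer to $-h<y<0$ gives $G\ge|D|\tanh(h|D|)$. Hence
$$0\le K\le2|D|e^{-2h|D|}.$$
The Cauchy–Schwarz inequality for this form gives $K\in\mathcal K$. The min–max principle gives the bounds on $\mu_n$.

(ii) Let $X=\sum_le^{-h'|l|}|\hat\phi(l)|$. Since $(|D|-\mu_n)\phi=K\phi$,
$$\big||k|-\mu_n\big|\,|\hat\phi(k)|\lesssim e^{-h'|k|}X .\tag{2.3}$$
If $n$ is large, then $r_n-\mu_n\le1/2$, and (2.3) gives
$$X\lesssim r_n^de^{-h'r_n}+X\sum_{||k|-r_n|>1}\frac{e^{-2h'|k|}}{||k|-r_n|}\lesssim r_n^de^{-h'r_n}+\frac X{r_n}.$$
Thus $X\lesssim r_n^de^{-h'r_n}$ for large $n$, and this bound is trivial for bounded $n$. It implies the estimate for $S\phi$. Together with (2.3) and $|\hat\phi(k)|\le1$, it implies the estimate for $\phi$.

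(iii) The matrix entries of $f(G)-f(|D|)$ are
$$\sum_n\big(f(\mu_n)-f(|k|)\big)\hat\phi_n(k)\overline{\hat\phi_n(l)} .$$
Now $|\mu_n-|k||\,|\hat\phi_n(k)|=|\widehat{K\phi_n}(k)|$. By (ii), the sum is bounded by a constant times $\sum_ne^{-h'(|k|+r_n)}\rho_n(l)$, which gives the claim. ∎

In particular $\Lambda^{\pm1}-|D|^{\pm1/2}\in\mathcal K$. Moreover $\sum_n\mu_n^{2\sigma}|\langle w,\phi_n\rangle|^2\simeq\|w\|_\sigma^2$ on $H^\sigma_0$. This holds for $\sigma\ge0$ by (iii), and for $\sigma<0$ by duality.

### 2.3 Three wave interactions

**Definition 2.4.** Let $\delta=\frac1{10}\sqrt{\tanh h}$, so that $\delta\le\nu_1/10$. For $\mathbf n=(n_1,n_2,n_3)$ with $n_1\le n_2\le n_3$, set
$$\Omega_{\mathbf n}=\nu_{n_3}-\nu_{n_2}-\nu_{n_1},\qquad \Gamma_{\mathbf n}=r_{n_3}-r_{n_2}.$$
The triple is *quasi-resonant* if $|\Omega_{\mathbf n}|\le\delta$.

**Lemma 2.5.** *Every quasi-resonant triple with $n_3$ large enough satisfies*
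$$\Gamma_{\mathbf n}\ge c\sqrt{r_{n_3}},\qquad r_{n_1}\le0.39\,\Gamma_{\mathbf n},\qquad r_{n_3}>r_{n_1}+r_{n_2}+3 .$$

*Proof.* We have $\nu_{n_3}-\nu_{n_2}\ge0.9\,\nu_{n_1}$, and therefore
$$\mu_{n_3}-\mu_{n_2}\ge0.9\,\nu_{n_1}(\nu_{n_3}+\nu_{n_2})\ge\max\big(2.61\,\mu_{n_1},\ 9\delta\,\nu_{n_3}\big).$$
The claims follow because $r_n-\mu_n$ is bounded and $1/2.61<0.39$. ∎

We shall use a consequence of the observability of the Schrödinger equation on tori [17, 18, 4]. *For every non-empty open set $O\subset\mathbb T^d$ there is $c_O>0$ such that every eigenfunction $\psi$ of the Laplacian satisfies*
$$\|\psi\|_{L^2(O)}\ge c_O\|\psi\|_0 .\tag{2.4}$$

**Proposition 2.6 (Small divisors).** *Let $\max b=0$. There is a set $\mathcal Z_b$ of Hausdorff dimension zero such that, for $h\notin\mathcal Z_b$, all but finitely many quasi-resonant triples satisfy*
$$|\Omega_{\mathbf n}|\ge e^{-0.95\,h\,\Gamma_{\mathbf n}} .$$

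*Proof.* It suffices to let $h$ vary in $J=[h_0,1.01h_0]$. Lemmas 2.3 and 2.5 hold uniformly on $J$ with $h_0$ in place of $h$, since the bottom lies below $y=-h_0$. In this proof constants may also depend on $b$.

**Step 1.** (Derivative of the eigenvalues) Increasing $h$ by $\tau$ amounts to taking $\eta\equiv\tau$. Hence (2.1) gives
$$\partial_hG=|D|^2-G^2=|D|K+K|D|-K^2 .$$
The entries on the right decay exponentially, uniformly on $J$, so $K$ is $C^1$ in operator norm. By the min–max principle each $\mu_n$ is Lipschitz in $h$. At a point of differentiability, first order perturbation theory gives a normalized eigenfunction $\phi$ with eigenvalue $\mu_n$ such that
$$\partial_h\mu_n=\|(\mu_n+K)\phi\|_0^2-\mu_n^2=2\mu_n\langle K\phi,\phi\rangle+\|K\phi\|_0^2 .$$
By Lemma 2.3(ii), for almost every $h\in J$,
$$c\,\langle K\phi,\phi\rangle\le\partial_h\nu_n\le Ce^{-0.98h_0r_n}.\tag{2.5}$$

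**Step 2.** (Lower bound) Among the numbers $|k|$, $k\ne0$, let $\varrho\le r_n$ be one closest to $\mu_n$. Let $\psi$ be the part of $\phi$ with frequencies $|k|=\varrho$. The squares $|k|^2$ are integers, so every other frequency satisfies $||k|-\mu_n|\ge1/(6r_n)$. Since $K$ is bounded and non-negative,
$$\|\phi-\psi\|_0\le6r_n\|K\phi\|_0\lesssim r_n\|K^{1/2}\phi\|_0,\qquad \|K^{1/2}\psi\|_0\lesssim r_n\|K^{1/2}\phi\|_0 .$$
The set $O=\{b>-h_0/10\}$ is open and non-empty, and $O\times(-\infty,-1.11h_0)$ lies below the bottom. By (2.2) and (2.4),
$$\|K^{1/2}\psi\|_0^2\gtrsim e^{-2.22h_0r_n}\|\psi\|_0^2 .$$
As $1\le\|\psi\|_0+\|\phi-\psi\|_0$, these inequalities and (2.5) give
$$\partial_h\nu_n\gtrsim r_n^{-2}e^{-2.22h_0r_n}.\tag{2.6}$$

**Step 3.** (Excluded depths) Let $\mathbf n$ be quasi-resonant for some $h\in J$, with $n_3$ large. We have $r_{n_1}\le0.39\Gamma_{\mathbf n}$, $\ r_{n_3}\ge\Gamma_{\mathbf n}$, $\ \partial_h\nu_{n_2}\ge0$ and $2.22\cdot0.39<0.9$. Hence (2.5) and (2.6) give
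$$-\partial_h\Omega_{\mathbf n}\ge2e^{-0.9h_0\Gamma_{\mathbf n}}\qquad\text{a.e. on }J .$$
Therefore the set $I_{\mathbf n}=\{h\in J:|\Omega_{\mathbf n}|\le e^{-0.95h_0\Gamma_{\mathbf n}}\}$ has diameter at most $e^{-0.05h_0\Gamma_{\mathbf n}}\le e^{-c\sqrt{r_{n_3}}}$. Every positive power of these diameters is summable over $\mathbf n$. The depths which belong to infinitely many $I_{\mathbf n}$ thus form a set of Hausdorff dimension zero. ∎

**Remark 2.7.** Exact resonances occur for a dense set of depths. Indeed $\nu_1$ is strictly increasing in $h$ by (2.6). The differences $\sqrt{r_{n_3}}-\sqrt{r_{n_2}}$ with large indices are dense in $(0,\infty)$, and $\nu_n-\sqrt{r_n}\to0$ locally uniformly in $h$. The intermediate value theorem then gives zeros of $\Omega_{(1,n_2,n_3)}$ in every interval.

## 3 Functional setting

### 3.1 Paradifferential calculus

Fix a smooth function $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1/20]$ and to $0$ on $[1/10,\infty)$. A complex valued symbol $\mathsf a(x,\xi)$ has order $q$ if
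$$|\mathsf a|_q=\max_{|\beta|\le2d+6}\ \sup_{|\xi|\ge1/2}|\xi|^{|\beta|-q}\|\partial_\xi^\beta\mathsf a(\cdot,\xi)\|_{C^{d+4}}<\infty .$$
We set $T_{\mathsf a}e_0=0$ and, for $k\ne0$,
$$T_{\mathsf a}e_k=\sum_j\chi(|j|/|k|)\,\hat{\mathsf a}(j,k)\,e_{k+j}.$$
The range of $T_{\mathsf a}$ consists of functions with zero average. For functions $f,g$ we put $R(f,g)=fg-T_fg-T_gf$. In $R(f,g)$ the frequencies of $f$ and $g$ differ by a factor at most $20$.

We use the following standard facts [23, 3]. An operator has order $q$ if it maps $H^\sigma$ to $H^{\sigma-q}$ for all $\sigma$. All operator norms are controlled by the seminorms of the symbols.

- If $\mathsf a,\mathsf a'$ have orders $q,q'$, then $T_{\mathsf a}$ has order $q$, and $T_{\mathsf a}T_{\mathsf a'}-T_{\mathsf a\mathsf a'}$ has order $q+q'-1$.
- The adjoint and the transpose of $T_{\mathsf a}$ equal $T_{\bar{\mathsf a}}$ and $T_{\mathsf a(x,-\xi)}$, up to operators of order $q-1$.
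- For $\sigma\ge0$, $\ \|R(f,g)\|_{\sigma+2}\lesssim\|f\|_{C^{d+4}}\|g\|_\sigma$.

### 3.2 Classes of cubic forms

For $w\in H^s_0(\mathbb T^d;\mathbb C)$ write
$$w^+=w,\qquad w^-=\bar w,\qquad w_n^\pm=\langle w^\pm,\phi_n\rangle,\qquad W=|D|^sw .$$
A continuous cubic form has a unique expansion in the monomials $w_{n_1}^{\iota_1}w_{n_2}^{\iota_2}w_{n_3}^{\iota_3}$, where $n_1\le n_2\le n_3$ and $\iota_i=\pm$. By its *coefficients* we mean those of this expansion. The operator
$$\mathcal L\mathcal C(w)=d\mathcal C(w)[-i\Lambda w]$$
multiplies each coefficient by $-i\,\iota\cdot\nu$, where $\iota\cdot\nu=\sum_i\iota_i\nu_{n_i}$.

A monomial is *quasi-resonant* if $|\iota\cdot\nu|\le\delta$. In that case $|\iota\cdot\nu|=|\Omega_{\mathbf n}|$, since all other combinations of signs give at least $\nu_1$. A form is *smoothing* if its coefficients are $O(r_{n_3}^{-M})$ for every $M$. Equivalently, it is bounded on every $H^{-M}_0$.

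**Definition 3.1 (Admissible forms).** A cubic form is *admissible* if it is a finite sum of expressions
$$\sum_{n\ge1}\ \sum_{k,l\in\mathbb Z^d}c_n(k,l)\,w_n^{\iota_1}\,\widehat{W^{\iota_2}}(k)\,\widehat{W^{\iota_3}}(l),\tag{3.1}$$
where $c_n(k,l)=0$ if $k=0$ or $l=0$ and, with $j=-k-l$,

- **(A1)** $|c_n(k,l)|\lesssim r_n^m\rho_n(j)$;
- **(A2)** $|c_n(k+p,l-p)-c_n(k,l)|\lesssim r_n^m\rho_n(j)\,|p|/\langle k\rangle$ for all $p\in\mathbb Z^d$;
- **(A3)** $|c_n(k,l)|\lesssim e^{-h'(|j|+r_n)}$ if $|j|>21\min(|k|,|l|)$.

Condition (A2) is automatic if (A1) holds with an extra factor $\langle k\rangle^{-1}$. In general, given (A1), it suffices to check (A2) when $|p|\le|k|/2$ and $|k|\ge C_0(|j|+r_n)$, for any fixed $C_0$. In the other cases it follows from (A1) after increasing $m$ by one.

We write (3.1) as $\sum_nw_n^{\iota_1}\int(A_nW^{\iota_2})W^{\iota_3}\,dx$, where
$$A_ne_k=\sum_j\alpha(j,k)e_{k+j},\qquad\alpha(j,k)=c_n(k,-j-k).$$

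**Lemma 3.2.** *Consider an admissible form.*

*(i) We have $\|A_n\|_{L^2\to L^2}\lesssim r_n^{m+d}$, and the form is $O(\|w\|_{s_0}\|w\|_s^2)$.*

*(ii) If $\mathsf a$ has order $1$, then $\|[A_n,T_{\mathsf a}]\|_{L^2\to L^2}\lesssim r_n^{m+d+1}|\mathsf a|_1$.*

*(iii) The coefficient of a quasi-resonant monomial is $O(e^{-h'\Gamma_{\mathbf n}})$.*

*Proof.* (i) Sum (A1) over $j$. Then use $\sum_nr_n^{m+d}|w_n^\pm|\lesssim\|w\|_{s_0}$.

(ii) Write $T_{\mathsf a}e_k=\sum_p\pi(p,k)e_{k+p}$. With $\pi_p=C\langle p\rangle^{-d-4}|\mathsf a|_1$ we have
$$|\pi(p,k)|\le\pi_p\langle k\rangle,\qquad|\pi(p,k+j)-\pi(p,k)|\le\pi_p|j| .$$
The commutator sends $e_k$ to the sum over $j,p$ of $e_{k+j+p}$ times
$$\big(\alpha(j,k+p)-\alpha(j,k)\big)\pi(p,k)+\alpha(j,k)\big(\pi(p,k)-\pi(p,k+j)\big).$$
This is $O\big(r_n^m\rho_n(j)\pi_p(|p|+|j|)\big)$ uniformly in $k$. Summing over $j$ and $p$ gives the claim.

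(iii) By (i) we may assume that $n_3$ is large. By (A1) and Lemma 2.3(ii), the coefficient is bounded by a constant times
$$r_{n_3}^m\sum_{j_1+j_2+j_3=0}\ \prod_{i=1}^3\langle j_i\rangle^s\rho_{n_i}(j_i).$$
Expand the product, and let $E\subset\{1,2,3\}$ be the set of factors in which the exponential part of $\rho_{n_i}$ is chosen.

- The term $E=\emptyset$ vanishes, because $r_{n_3}>r_{n_1}+r_{n_2}+3$.
- If $3\in E$, the term contains the factor $e^{-h'r_{n_3}}$, and $r_{n_3}\ge\Gamma_{\mathbf n}$.
- If $3\notin E\ne\emptyset$, the triangle inequality gives $\sum_{i\in E}|j_i|\ge\Gamma_{\mathbf n}-2$.

In each case the sum is at most a power of $r_{n_3}$ times $e^{-h'\Gamma_{\mathbf n}}$, for every $h'<h$. The power is absorbed because $\Gamma_{\mathbf n}\ge c\sqrt{r_{n_3}}$. ∎

## 4 Para-differential reduction

In this section we write (1.1) as a single complex equation whose quadratic part is explicit.

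**Proposition 4.1.** *For every $s\ge s_0$ there are $\epsilon_*>0$ and a map $(\eta,\psi)\mapsto w\in H^s_0(\mathbb T^d;\mathbb C)$, defined when $\mathcal N_{s_0}<\epsilon_*$ and $\mathcal N_s<\infty$, such that the following holds for $\sigma\in\{s_0,s\}$.*

*(i)* **Boundedness:** *$\|w\|_\sigma\simeq\mathcal N_\sigma(\eta,\psi)$ and $2H=\|w\|_0^2+O(\|w\|_{s_0}^3)$.*

*(ii)* **Conjugation:** *if $(\eta,\psi)$ solves (1.1), then*
$$\partial_tw=-i\Lambda w+\mathcal Pw+F_2+F_{\ge3},\qquad\mathcal P=-T_V\cdot\nabla-iT_\gamma .\tag{4.1}$$
*Here, with $\zeta=\operatorname{Re}w$ and $\theta=\Lambda^{-1}\operatorname{Im}w$:*

- *$\gamma$ is real and even in $\xi$, and $|V|_0+|\gamma|_{1/2}\lesssim\|w\|_{s_0}$;*
- *$|V-\nabla\theta|_0+\big|\gamma+\tfrac12(G\zeta)|\xi|^{1/2}\big|_{1/2}\lesssim\|w\|_{s_0}^2$;*
- *$\|F_2\|_\sigma\lesssim\|w\|_{s_0}\|w\|_\sigma$ and $\|F_{\ge3}\|_\sigma\lesssim\|w\|_{s_0}^2\|w\|_\sigma$;*
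- *the quadratic term $F_2$ is given by*

$$\begin{aligned}\operatorname{Re}F_2={}&-(GT_\zeta G+\operatorname{div}T_\zeta\nabla)\theta-T_{\Delta\theta+\frac12G^2\theta}\,\zeta-\tfrac12T_{G\zeta}(\Lambda-|D|^{1/2})\Lambda\theta\\&-GR(\zeta,G\theta)-\operatorname{div}R(\zeta,\nabla\theta),\\ \operatorname{Im}F_2={}&-[\Lambda,T_{\nabla\theta}\cdot\nabla]\theta+\tfrac12\big(\Lambda T_{G\zeta}-T_{G\zeta}|D|^{1/2}\big)\zeta\\&+\tfrac12\Lambda\big(R(G\theta,G\theta)-R(\nabla\theta,\nabla\theta)\big).\end{aligned}\tag{4.2}$$

*Proof.* We allow $U=(\eta,\psi)$ to be complex valued and small in $H^{s_0}_0\times H^{s_0}_0$. Squares such as $|\nabla\eta|^2$ are extended holomorphically, as $\nabla\eta\cdot\nabla\eta$. Let $X(U)$ be the vector field of (1.1), and for a holomorphic map $f$ let $\dot f=df(U)[X(U)]$.

By Lemma A.1, the functions $B$, $V$, $a=1+\dot B+V\cdot\nabla B$ and $\dot a$ depend holomorphically on $U$, with values in $C^{d+4}$. Set
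$$\omega=\psi-T_B\eta,\qquad\lambda=\big((1+|\nabla\eta|^2)|\xi|^2-(\nabla\eta\cdot\xi)^2\big)^{1/2}.$$
We write $O_\tau$ for a term bounded in $H^\tau$ by $C(\|\eta\|_s+\|\omega\|_{s+1/2})$.

**Step 1.** (The good unknown) From $\nabla\psi=V+B\nabla\eta$ we obtain
$$\nabla\omega=V+T_{\nabla\eta}B-T_{\nabla B}\eta+R(B,\nabla\eta).\tag{4.3}$$
Lemma A.2 gives $B,V=O_{s-1/2}$ and
$$\dot\eta=T_\lambda\omega-T_V\cdot\nabla\eta+O_s .\tag{4.4}$$
Together with (4.3), this shows that $\mathcal N_s\simeq\|\eta\|_s+\|\omega\|_{s+1/2}$.

Equations (1.1) can be written as $\dot\eta=B-V\cdot\nabla\eta$ and $\dot\psi=-\eta+B\dot\eta-\frac12(|V|^2+B^2)$. Decomposing the products gives
$$\dot\omega=-T_{1+\dot B}\,\eta-T_V\cdot V-T_{V\cdot\nabla\eta}B+O_{s+1/2}.$$
On the other hand, (4.3) gives
$$T_V\cdot\nabla\omega=T_V\cdot V+T_{V\cdot\nabla\eta}B-T_{V\cdot\nabla B}\,\eta+O_{s+1/2}.$$
Adding these identities, we find
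$$\dot\omega=-T_V\cdot\nabla\omega-T_a\eta+O_{s+1/2}.\tag{4.5}$$

**Step 2.** (Symmetrization) Define
$$w_R=T_{\sqrt a}\,\eta,\qquad w_I=\big(\Lambda-|D|^{1/2}+T_{\sqrt\lambda}\big)\omega,\qquad w=w_R+iw_I,\qquad\gamma=\sqrt{a\lambda}-|\xi|^{1/2}.$$
For real $U$, the functions $w_R,w_I$ and the symbol $\gamma$ are real. By (4.4), (4.5) and symbolic calculus,
$$\dot w_R=-T_V\cdot\nabla w_R+T_{\sqrt{a\lambda}}\,w_I+O_s,\qquad\dot w_I=-T_V\cdot\nabla w_I-T_{\sqrt{a\lambda}}\,w_R+O_s .$$
Since $\Lambda-|D|^{1/2}\in\mathcal K$, it follows that $F:=\dot w+i\Lambda w-\mathcal Pw=O_s$.

**Step 3.** (Taylor expansion) By the inverse function theorem, the map $U\mapsto(\eta,\omega)$ is biholomorphic near zero in $H_0^{s_0}\times H_0^{s_0}$. So is $(\eta,\omega)\mapsto(w_R,w_I)$, from $H_0^{s_0}\times H_0^{s_0+1/2}$ to $H_0^{s_0}\times H_0^{s_0}$.

When its symbols are frozen, the second map is a linear operator. It is close to $(\eta,\omega)\mapsto(\eta,\Lambda\omega)$ in operator norm also at the level $s$. Hence
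$$\|w_R\|_s+\|w_I\|_s\simeq\|\eta\|_s+\|\omega\|_{s+1/2}.$$
This proves the equivalence of norms in (i). The formula for $H$ is its Taylor expansion.

Now fix real $(w_R,w_I)\in H^s_0\times H^s_0$. The function $z\mapsto F(zw_R,zw_I)$ is holomorphic with values in $L^2$ for $|z|<c/\|w\|_{s_0}$, and it is bounded in $H^s$ by $C|z|\|w\|_s$. It vanishes to second order at $z=0$, because the linearized equation is $\dot w=-i\Lambda w$. Cauchy's inequalities give the bounds for its quadratic part $F_2$ and for the remainder $F_{\ge3}$. The same argument applies with $s_0$ in place of $s$.

The bounds on $V$ and $\gamma$ follow from holomorphy and from the expansions
$$B=G\psi+O(U^2),\qquad a=1-G\eta+O(U^2),\qquad\lambda=|\xi|+O(U^2).$$

**Step 4.** (The quadratic terms) By (2.1), the function $u=\eta+i\Lambda\psi$ satisfies $\dot u=-i\Lambda u+N_2+O(U^3)$, where
$$N_2=-G(\eta G\psi)-\operatorname{div}(\eta\nabla\psi)+\tfrac i2\Lambda\big((G\psi)^2-|\nabla\psi|^2\big).$$
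Moreover $w=u+\Psi_2+O(U^3)$, with $\Psi_2=-\frac12T_{G\eta}\eta-i\Lambda T_{G\psi}\eta$. The quadratic part of $\dot w+i\Lambda w$ is therefore $N_2+d\Psi_2[(G\psi,-\eta)]+i\Lambda\Psi_2$, that is,
$$N_2-\tfrac12T_{G^2\psi}\eta-\tfrac12T_{G\eta}G\psi+GT_{G\psi}\eta+\tfrac i2\Lambda T_{G\eta}\eta-i\Lambda T_{G\psi}G\psi ,$$
evaluated at $(\eta,\psi)=(\zeta,\theta)$. We decompose the products in $N_2$ into paraproducts and remainders. We then subtract the quadratic part $\mathcal P_1w$ of $\mathcal Pw$, where
$$\mathcal P_1=-T_{\nabla\theta}\cdot\nabla+\tfrac i2T_{G\zeta}|D|^{1/2}.\tag{4.6}$$
The result is (4.2). ∎

## 5 The normal form reduction for the Sobolev energy

Let $s\ge s_1:=s_0+1$, and consider a solution given by Proposition 2.1 with $\mathcal N_{s_0}<\epsilon_*$.

The computations below are justified by Friedrichs' argument. The commutators $[\chi(\tau|D|),\mathcal P-i\Lambda]$ are uniformly bounded on $H^s$ and tend strongly to zero as $\tau\to0$. Hence $\chi(\tau|D|)w$ solves (4.1), with the same $\mathcal P,F_2,F_{\ge3}$, up to an error which tends to zero in $L^1_tH^s$. It follows that $w\in C_tH^s$, and that the energy identities below hold after integration in time.

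For $N\ge1$ set
$$f_N(\mu)=\mu^{2s}\Big(1-\chi\Big(\frac\mu{20N}\Big)\Big),\qquad E_N(w)=\langle f_N(G)w,w\rangle .$$
The function $f_N$ vanishes for $\mu\le N$ and equals $\mu^{2s}$ for $\mu\ge2N$. Thus
$$E_N\lesssim\|w\|_s^2\lesssim E_N+N^{2s}\|w\|_0^2 .\tag{5.1}$$
**All the constants in Lemma 5.1 and Proposition 5.2 are independent of $N$ and $b$.** In particular $f_N(|\xi|)$ is uniformly a symbol of order $2s$, and $f_N(G)-f_N(|D|)\in\mathcal K$ uniformly.

We have $\mathcal P-\mathcal P_1=-iT_{\mathsf a}$, with $\mathsf a$ real and $|\mathsf a|_1\lesssim\|w\|_{s_0}^2$. By (4.1) and symbolic calculus,
$$\frac d{dt}E_N=\mathcal C_N(w)+O(\|w\|_{s_0}^2\|w\|_s^2),\qquad\mathcal C_N(w)=2\operatorname{Re}\langle\mathcal P_1w+F_2,\ f_N(G)w\rangle .\tag{5.2}$$

**Lemma 5.1.** *The form $\mathcal C_N$ is admissible. Its coefficients with $\mu_{n_3}\le N$ vanish.*

*Proof.* The second claim holds because $f_N(G)w=0$ on the span of the modes with $\mu_n\le N$.

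For the first claim, write each of $G$, $\Lambda^{\pm1}$, $f_N(G)$ in (4.2), (4.6) and (5.2) as a Fourier multiplier plus an element of $\mathcal K$. Move the outer operators onto the last factor of the scalar product. Then $\mathcal C_N$ is a finite sum of terms of the following form and of their conjugates:
$$\sum_{j+k+l=0}\mathfrak t(j,k,l)\,\widehat{S_1w^{\iota_1}}(j)\,\widehat{S_2w^{\iota_2}}(k)\,\widehat{S_3w^{\iota_3}}(l).$$
Each $S_i$ is the identity or belongs to $\mathcal K$, and $\mathfrak t$ is supported in $|j|\le20|k|$. Moreover $|\mathfrak t|\lesssim|k|^m$ if $S_3\in\mathcal K$, and $|\mathfrak t|\lesssim|k|^m|l|^{2s}$ otherwise. We distinguish four cases.

*Case 1: paraproduct terms with $S_2=S_3=\mathrm{Id}$.* We claim that $|j|\le|k|/9$ on the support, and that
$$|\partial_k^\beta[\mathfrak t(j,k,-j-k)]|\lesssim\langle j\rangle^m|k|^{2s-|\beta|},\qquad|\beta|\le1 .\tag{5.3}$$
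For the terms coming from $F_2$, the symbol $\mathfrak t$ is the product of $f_N(|l|)\chi(|j|/|k|)$, of a polynomially bounded function of $j$, and of one of
$$\frac{|k+j||k|-(k+j)\cdot k}{|k|^{1/2}},\qquad1,\qquad\frac{(|k+j|^{1/2}-|k|^{1/2})\,k_i}{|k|^{1/2}},\qquad|k+j|^{1/2}-|k|^{1/2}.$$
By Taylor's formula in $j$, these four functions are $O(\langle j\rangle^2)$, with $k$-gradient $O(\langle j\rangle^2/|k|)$.

The operator $\mathcal P_1$ is a sum of terms $-iT_g\ell(D)$, where $g$ is real and linear in $w$, and $\ell(\xi)$ is $\xi_i$ or $|\xi|^{1/2}$. We treat such a term together with its conjugate. The entry from $e_k$ to $e_{k+j}$ of $f_N(|D|)\mathcal P_1+\mathcal P_1^*f_N(|D|)$ is a sum of terms
$$-i\hat g(j)\Big[f_N(|k+j|)\,\chi\Big(\frac{|j|}{|k|}\Big)\ell(k)-f_N(|k|)\,\chi\Big(\frac{|j|}{|k+j|}\Big)\ell(k+j)\Big].$$
The bracket vanishes at $j=0$, so (5.3) follows from the mean value theorem.

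Expanding the first factor in eigenfunctions, we obtain (3.1) with
$$c_n(k,l)=\widehat{S_1\phi_n}(j)\,\mathfrak t(j,k,l)\,|k|^{-s}|l|^{-s}.$$
Conditions (A1) and (A2) follow from (5.3) and Lemma 2.3(ii). Condition (A3) is void.

*Case 2: terms containing $R$, with $S_1=S_2=S_3=\mathrm{Id}$.* Here $|j|\simeq|k|$ and $|l|\le21\min(|j|,|k|)$. We expand the third factor in eigenfunctions. The resulting kernel is bounded by a constant times
$$\rho_n(l)\,|l|^{2s}|k|^{m-2s}\lesssim\rho_n(l)\,|l|^{m+1}|k|^{-1}.$$
This gives (A1) and (A2). Condition (A3) is again void.

*Case 3: exactly one $S_i$ is in $\mathcal K$, and the term is not in Case 1.* We expand that factor in eigenfunctions. By Lemma 2.3(ii) it contributes $e^{-h'(|p|+r_n)}$, where $p$ is its frequency.

If $i=2$, or if $i=1$ and the term contains $R$, then $|p|$ dominates the other frequencies up to a constant, and all powers are absorbed. If $i=3$, then $|\mathfrak t|\,|j|^{-s}|k|^{-s}\lesssim|k|^{-1}$, because $s\ge m+1$. In each case the kernel is bounded by a constant times $e^{-h'(|p|+r_n)}$ divided by the larger of the other two frequencies. This gives (A1)–(A3).

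*Case 4: at least two $S_i$ are in $\mathcal K$.* We expand one of these factors in eigenfunctions and the other two in the Fourier coefficients of $W^\pm$. Any one of $|j|,|k|,|l|$ is at most the sum of the other two. Hence the kernel is $O(e^{-h'(r_n+|k'|+|l'|)})$ in its own variables $k',l'$, which gives (A1)–(A3). ∎

Let $\mathcal C_N^{\mathrm{res}}$ be the sum of the quasi-resonant monomials of $\mathcal C_N$.

**Proposition 5.2 (Quasi-resonant normal form).** *There is a cubic form $\mathcal B_N$ with the following properties.*

*(i)* **Boundedness:** $|\mathcal B_N(w)|\lesssim\|w\|_{s_0}\|w\|_s^2$.

*(ii)* **Cancellation:** *along solutions of (4.1),*
$$\frac d{dt}\big(E_N+\mathcal B_N\big)=\mathcal C_N^{\mathrm{res}}(w)+O(\|w\|_{s_0}^2\|w\|_s^2).$$

*Proof.* **Step 1.** (The main correction) Consider one of the terms (3.1) of $\mathcal C_N$, and set
$$\Theta=\iota_1\nu_n+\iota_2|k|^{1/2}+\iota_3|l|^{1/2},\qquad\tilde c_n(k,l)=\frac{1-\vartheta(\Theta)}{i\Theta}\,c_n(k,l).$$
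Here $\vartheta$ is smooth, equal to $1$ on $[-\delta/2,\delta/2]$, and supported in $[-\delta,\delta]$. Let $\mathcal B'$ be the sum of the forms (3.1) with kernels $\tilde c_n$.

The form $\mathcal B'$ is admissible. Only (A2) needs a proof, and we may assume $|k|\ge C_0(|j|+r_n)$. Fix $j$. If $\iota_2=-\iota_3$, then $|\nabla_k\Theta|\lesssim|j||k|^{-3/2}$. If $\iota_2=\iota_3$, then $|\Theta|\gtrsim|k|^{1/2}$ and $|\nabla_k\Theta|\lesssim|k|^{-1/2}$. In both cases the gradient of $(1-\vartheta(\Theta))/\Theta$ is $O(\langle j\rangle/|k|)$, as required.

When $\iota_2=\iota_3$ we also have $|k|^{1/2}+|l|^{1/2}\le|\Theta|+\nu_n$. Hence
$$|\tilde c_n(k,l)|\lesssim r_n^{m+1}\rho_n(j)\,\big(|k|^{1/2}+|l|^{1/2}\big)^{-1}\qquad\text{if }\iota_2=\iota_3 .\tag{5.4}$$

**Step 2.** (The remainder $\mathcal R=\mathcal C_N+\mathcal L\mathcal B'$ is smoothing) The form $\mathcal R$ consists of terms of two kinds.

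The terms of the first kind have kernel $\vartheta(\Theta)c_n(k,l)$. For non-zero $j,k,l\in\mathbb Z^d$ with $j+k+l=0$, concavity gives
$$\big|\pm|j|^{1/2}\pm|k|^{1/2}\pm|l|^{1/2}\big|\ge\tfrac12 .$$
If $n$ is large and $||j|-r_n|\le1$, then $|\nu_n-|j|^{1/2}|\le1/4$, so $|\Theta|\ge1/4>\delta$. Consequently $\rho_n(j)\lesssim e^{-h'(|j|+r_n)}$ on the support of $\vartheta(\Theta)$, for all $n$.

On the same support, $|k|^{1/2}+|l|^{1/2}\le2\nu_n$ if $\iota_2=\iota_3$. If $\iota_2=-\iota_3$, then
$$0.9\,\nu_1\le\big||k|^{1/2}-|l|^{1/2}\big|\le\frac{|j|}{|k|^{1/2}+|l|^{1/2}} .$$
In both cases $|k|^{1/2}+|l|^{1/2}\lesssim|j|+r_n$. The kernel therefore decays faster than any power of $r_n+|k|+|l|$.

The terms of the second kind are obtained from $\mathcal B'$ by letting $\Lambda-|D|^{1/2}\in\mathcal K$ act on the second or third factor. By (A1) and (A3),
$$|\tilde c_n(k,l)|\,e^{-h'\min(|k|,|l|)}\lesssim e^{-c(r_n+|k|+|l|)} .$$
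These terms are therefore smoothing as well.

**Step 3.** (No loss of derivatives) Let $Y=\mathcal Pw+F_2+F_{\ge3}$. We claim that
$$\frac d{dt}\mathcal B'=\mathcal L\mathcal B'+O(\|w\|_{s_0}^2\|w\|_s^2).\tag{5.5}$$
Write each term of $\mathcal B'$ as $\sum_nw_n^{\iota_1}\int(A_nW^{\iota_2})W^{\iota_3}dx$. When $Y$ falls on the first factor, we use Lemma 3.2(i) and $\|Y\|_{s_0-1}\lesssim\|w\|_{s_0}^2$.

For the other two factors, note that $|D|^sY=\mathcal PW+O(\|w\|_{s_0}\|w\|_s)$ in $L^2$. The error is acceptable by Lemma 3.2(i). The symbol $\gamma$ is real and even, so $\mathcal P$ acts on $W^\iota$ as $\mathcal P^\iota=-T_V\cdot\nabla-i\iota T_\gamma$. The transpose of $\mathcal P^\iota$ is $T_V\cdot\nabla-i\iota T_\gamma$, up to an operator of norm $O(\|w\|_{s_0})$ on $L^2$. It remains to bound on $L^2$ the operator
$$-[A_n,T_V\cdot\nabla]-i\big(\iota_2A_nT_\gamma+\iota_3T_\gamma A_n\big).$$
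The first term is controlled by Lemma 3.2(ii). So is the second if $\iota_2=-\iota_3$, because it is then a commutator. If $\iota_2=\iota_3$, then (5.4) shows that $A_n|D|^{1/2}$ and $|D|^{1/2}A_n$ are bounded, and this compensates the order of $T_\gamma$.

In all cases the norm is $O(r_n^{m+d+1}\|w\|_{s_0})$. Multiplying by $|w_n^{\iota_1}|\,\|w\|_s^2$ and summing over $n$ proves (5.5).

**Step 4.** (The smoothing correction) Define a form $\mathcal B''$ by its coefficients.

- For a monomial with $|\iota\cdot\nu|>\delta$, take the coefficient of $\mathcal R$ divided by $i\,\iota\cdot\nu$.
- For a quasi-resonant monomial, take the opposite of the coefficient of $\mathcal B'$.

By Step 2, Lemma 3.2(iii) and Lemma 2.5, the form $\mathcal B''$ is smoothing. Like every smoothing form, it satisfies
$$\frac d{dt}\mathcal B''=\mathcal L\mathcal B''+O(\|w\|_0^2\|Y\|_0)=\mathcal L\mathcal B''+O(\|w\|_{s_0}^4).\tag{5.6}$$
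Set $\mathcal B_N=\mathcal B'+\mathcal B''$. Comparing coefficients gives $\mathcal C_N+\mathcal L\mathcal B_N=\mathcal C_N^{\mathrm{res}}$. Now (ii) follows from (5.2), (5.5) and (5.6), and (i) follows from Lemma 3.2(i). ∎

### 5.1 Energy estimates and proof of Theorems 1.1 and 1.2

**The bootstrap.** Let $1\le N\lesssim|\log\varepsilon|^2$, $T>0$ and $\varkappa\ge0$, with $\varkappa\varepsilon T\le1$. Suppose that a cubic form $\mathcal B$ satisfies
$$|\mathcal B|\lesssim\|w\|_{s_0}\|w\|_s^2,\qquad\Big|\frac d{dt}(E_N+\mathcal B)\Big|\lesssim\varkappa\|w\|_0^3+\|w\|_{s_0}^2\|w\|_s^2 .\tag{5.7}$$
We claim that there are $L,c>0$ such that, if $\varepsilon$ is small and $T\le c\,\varepsilon^{-2}N^{-2s_0}$, the solution exists on $[0,T]$ and satisfies
$$\|w(t)\|_s\le LN^s\varepsilon .\tag{5.8}$$

Assume (5.8) on a subinterval $[0,T']$, with $L\ge1$. Conservation of $H$ and Proposition 4.1(i) give
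$$\|w\|_0^2\le C\varepsilon^2+C(LN^s\varepsilon)^3\le2C\varepsilon^2$$
for small $\varepsilon$. By interpolation, $\|w\|_{s_0}\lesssim LN^{s_0}\varepsilon$. Integrating (5.7) and using (5.1), we obtain
$$\|w(t)\|_s^2\le C_1N^{2s}\varepsilon^2\big(1+L^3N^{s_0}\varepsilon+L^4N^{2s_0}\varepsilon^2T\big),$$
where $C_1\ge1$ does not depend on $L$. Choose $L^2=12C_1$, then $c=L^{-4}$, and then $\varepsilon_0$ small. The last inequality gives (5.8) with $L/2$ in place of $L$.

As long as (5.8) holds, we have $\mathcal N_{s_0}<\epsilon_*/2$, $\eta\ge-h/2$ and $a\ge1/2$. Proposition 2.1 and the continuity of $\|w(t)\|_s$ now prove the claim.

**Proof of Theorem 1.2.** By Lemmas 5.1, 3.2(iii) and 2.5, the coefficients of $\mathcal C_N^{\mathrm{res}}$ are $O(e^{-c\sqrt{r_{n_3}}})$, and they vanish unless $r_{n_3}>N$. Hence, for some $c_1>0$,
$$|\mathcal C_N^{\mathrm{res}}(w)|\lesssim e^{-c_1\sqrt N}\|w\|_0^3 .$$
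By Proposition 5.2, (5.7) holds with $\mathcal B=\mathcal B_N$ and $\varkappa=e^{-c_1\sqrt N}$. Given $T\le\varepsilon^{-2}$, take
$$N=\max\big(1,\ c_1^{-2}\log^2(e+\varepsilon T)\big).$$
Then $\varkappa\varepsilon T\le1$ and $N\lesssim|\log\varepsilon|^2$. The bootstrap applies whenever $T\le c\,\varepsilon^{-2}|\log\varepsilon|^{-4s_0}$. Evaluating (5.8) at $t=T$ proves the theorem, with $\kappa=4s_0$. ∎

**Proof of Theorem 1.1.** Let $h\notin\mathcal Z_b$. Fix $N$, independent of $\varepsilon$, so large that the inequality of Proposition 2.6 holds for all quasi-resonant triples with $\mu_{n_3}>N$. By Lemma 5.1, only these triples occur in $\mathcal C_N^{\mathrm{res}}$.

Let $\mathcal B'''$ be obtained by dividing each non-zero coefficient of $\mathcal C_N^{\mathrm{res}}$ by $i\,\iota\cdot\nu$. By Lemma 3.2(iii) with $h'=0.99h$, its coefficients are $O(e^{-0.04h\Gamma_{\mathbf n}})$. By Lemma 2.5 it is smoothing, so it satisfies (5.6). Moreover $\mathcal L\mathcal B'''=-\mathcal C_N^{\mathrm{res}}$.

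Thus (5.7) holds with $\mathcal B=\mathcal B_N+\mathcal B'''$ and $\varkappa=0$, with constants that now depend also on $b$. Since $N$ is fixed, the bootstrap gives $\|w(t)\|_s\le C\varepsilon$ for $t\le c\,\varepsilon^{-2}$. ∎

## A The Dirichlet–Neumann operator for complex surfaces

We prove here the two facts about $G(\eta)$ used above. The method is that of [3, 1]. We give the argument because we need complex valued $\eta$ and constants independent of $b$.

Let $I=[-h/4,0]$. Let $\beta(z)$ be smooth, equal to $1$ on $I$ and to $0$ for $z\le-h/2$. For small real $\eta$, the substitution $y=z+\beta(z)\eta(x)$ maps $\mathcal D_0$ onto $\mathcal D_\eta$ and is the identity near the bottom. Let $v(x,z)$ be the potential $\Phi$ in these variables.

**Lemma A.1 (Holomorphic extension).** *Let $\sigma\ge d+10$ and $0\le k\le4$. The map $(\eta,\psi)\mapsto\partial_z^k\nabla_{x,z}v\in C(I;H^{\sigma-k-2})$ extends to a bounded holomorphic map on a complex ball of $H^\sigma\times H^\sigma$ centered at zero. The radius and the bound do not depend on $b$. In particular $B$, $V$ and $X$ are holomorphic with values in $H^{\sigma-2}$, and (2.1) holds.*

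*Proof.* The function $v$ has trace $\psi$ at $z=0$ and satisfies $\iint_{\mathcal D_0}\mathsf M(\eta)\nabla_{x,z}v\cdot\nabla_{x,z}\varphi=0$ for all $\varphi\in H^1(\mathcal D_0)$ with zero trace at $z=0$. Here
$$\mathsf M(\eta)=\begin{pmatrix}(1+\beta'\eta)\mathrm{Id}&-\beta\nabla\eta\\-\beta\nabla\eta^\top&\dfrac{1+\beta^2|\nabla\eta|^2}{1+\beta'\eta}\end{pmatrix}.$$

Let $\mathcal Y=L^2([-h/2,0];H^{\sigma-1})$. For a vector field $f\in\mathcal Y$, extended by zero, consider first the problem $\iint(\nabla_{x,z}v-f)\cdot\nabla_{x,z}\varphi=0$ with trace $\psi$. Lifting $\psi$ inside the strip $z>-h/2$ gives
$$\|\nabla_{x,z}v\|_{L^2(\mathcal D_0)}\lesssim\|\psi\|_{1/2}+\|f\|_{L^2},$$
uniformly in $b$. The solution is harmonic for $-h<z<-h/2$, so all its derivatives on $z=-3h/4$ obey the same bound. Solving by Fourier series in the strip $-3h/4<z<0$ then gives
$$\|\nabla_{x,z}v\|_{\mathcal Y}\lesssim\|\psi\|_\sigma+\|f\|_{\mathcal Y}.$$

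The matrix $\mathrm{Id}-\mathsf M(\eta)$ is holomorphic in $\eta$, is supported in $z\ge-h/2$, and acts on $\mathcal Y$ with norm $O(\|\eta\|_\sigma)$. Taking $f=(\mathrm{Id}-\mathsf M(\eta))\nabla_{x,z}v$ and summing a Neumann series gives the holomorphic extension with values in $\mathcal Y$. On $I$ the equation is
$$\partial_z^2v+\sum_{i=1}^d\tilde\partial_i^2v=0,\qquad\tilde\partial_i=\partial_i-(\partial_i\eta)\partial_z .\tag{A.1}$$
Solving it for $\partial_z^2v$ gives $\partial_z^k\nabla_{x,z}v\in L^2(I;H^{\sigma-1-k})$ for $k\le5$, and hence the stated regularity. Note that $B=\partial_zv|_{z=0}$.

Finally, let $\eta$ be real. Since the substitution is the identity near the bottom, the derivative of $\Phi$ in the direction $\eta'$ is again a variational harmonic function. Its trace on the surface is $-B\eta'$. Differentiating the definition of $G(\eta)\psi$ and using $\Delta_{x,y}\Phi=0$ gives (2.1). ∎

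**Lemma A.2 (Paralinearization).** *Let $s\ge s_0$. Let $(\eta,\psi)$ be complex valued and small enough in $H_0^{s_0}\times H_0^{s_0}$, depending on $s$, with $\eta\in H^s$ and $\omega\in H^{s+1/2}$. Then, in the notation of Section 4, $B,V=O_{s-1/2}$ and (4.4) holds.*

*Proof.* **Step 1.** (Equation for the good unknown) For a function $f(x,z)$ set $f^\sharp=f-T_{\partial_zf}\,\eta$, and let $\mathsf D_i=\partial_i-T_{\partial_i\eta}\partial_z$. Direct computation gives $(\partial_zf)^\sharp=\partial_zf^\sharp$ and
$$(\tilde\partial_if)^\sharp-\mathsf D_if^\sharp=-R(\partial_i\eta,\partial_zf)+\big(T_{\partial_i\eta\,\partial_z^2f}-T_{\partial_i\eta}T_{\partial_z^2f}\big)\eta .$$
For $f=v$, $\partial_zv$ or $\tilde\partial_iv$, the right-hand side is $O_{s+1}$ uniformly on $I$. Indeed it involves only low norms of $f$, which are controlled by Lemma A.1.

Let $u$ be $v^\sharp$ minus its average in $x$. Applying the identity twice to (A.1), we obtain
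$$\partial_z^2u+\sum_i\mathsf D_i^2u=O_s,\qquad u|_{z=0}=\omega .$$

Put $\alpha=1+|\nabla\eta|^2$ and $A_\pm=(i\nabla\eta\cdot\xi\pm\lambda)/\alpha$. Then $A_++A_-=2i\nabla\eta\cdot\xi/\alpha$ and $A_+A_-=-|\xi|^2/\alpha$. The coefficient of $\partial_z^2u$ in the equation is $\mathrm{Id}+\sum_iT_{\partial_i\eta}^2$. On functions with zero average it is invertible, with inverse $T_{1/\alpha}$ up to an operator of order $-1$. Hence
$$(\partial_z-T_{A_-})(\partial_z-T_{A_+})u=\mathcal E_0\partial_zu+\mathcal E_1u+O_s,\tag{A.2}$$
where $\mathcal E_0$ and $\mathcal E_1$ have orders $0$ and $1$.

**Step 2.** (Parabolic estimates) The operators $T_{A_\pm}\mp|D|$ have order one and small norm on the Sobolev spaces with index in $[-1,s+2]$. By a Neumann series, the maximal regularity estimate for $\partial_z+|D|$ therefore holds for $\partial_z-T_{A_-}$ in the direction of increasing $z$. Likewise it holds for $\partial_z-T_{A_+}$ in the direction of decreasing $z$.

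Precisely, for $-1\le\sigma\le s$, a source in $L^2_zH^\sigma$ and a datum in $H^{\sigma+1/2}$ give a unique solution in $L^2_zH^{\sigma+1}$, which also lies in $C_zH^{\sigma+1/2}$. No reality assumption is needed here.

Let $g=(\partial_z-T_{A_+})u$. Suppose that $\nabla_{x,z}u\in L^2([-\ell,0];H^\sigma)$ for some $0\le\sigma\le s$. By Lemma A.1 this is true for $\sigma=0$ and $\ell=h/4$. Multiply $g$ by a cut-off which vanishes near $z=-\ell$ and equals $1$ on $[-\ell/2,0]$. The forward estimate and (A.2) give
$$g\in L^2_zH^{\sigma+1}\cap C_zH^{\sigma+1/2}\quad\text{on }[-\ell/2,0].$$
The backward estimate, with datum $\omega\in H^{s+1/2}$, then gives $\nabla_{x,z}u\in L^2([-\ell/2,0];H^{\min(\sigma+1,s)})$.

After finitely many steps we reach $\sigma=s$. All the bounds are linear in $\|\eta\|_s+\|\omega\|_{s+1/2}$, so $g|_{z=0}=O_{s+1/2}$.

**Step 3.** (Traces) Up to its average, $B$ is the value at $z=0$ of $\partial_zu+T_{\partial_z^2v}\,\eta$. Hence
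$$B=T_{A_+}\omega+O_s .$$
By (4.3), $V=\nabla\omega-T_{\nabla\eta}B+O_s$. Thus $B,V=O_{s-1/2}$. Finally,
$$\begin{aligned}G(\eta)\psi=B-V\cdot\nabla\eta&=B-T_{\nabla\eta}\cdot V-T_V\cdot\nabla\eta+O_s\\&=T_{\alpha A_+-i\nabla\eta\cdot\xi}\,\omega-T_V\cdot\nabla\eta+O_s .\end{aligned}$$
Since $\alpha A_+-i\nabla\eta\cdot\xi=\lambda$, this is (4.4). ∎
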